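# A first order convergence analysis of the immersed boundary method for the Peskin problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fully discrete immersed boundary (IB) method converges for the Peskin problem, in which a closed elastic curve moves freely in a two-dimensional Stokes fluid. The discrete delta function has width proportional to the mesh size $h$, and the markers may be arbitrarily dense. As long as the exact curve stays smooth and embedded, the position error is $O(h+\tau)$ in $L^q$ for every $q<2$, where $\tau$ is the time step. The errors in the tangent vector and in the velocity gradient are $O((h+\tau)^{1/2})$ in the energy norms. The result covers the explicit scheme for $\tau\le ch$ and the semi-implicit scheme for $\tau\le c/|\ln h|$. The proof views the method as a gradient flow with an explicitly treated mobility. It combines a corrected velocity profile, a rough error estimate in the energy norm, and a refined error estimate obtained by duality. To our knowledge, this is the first convergence theorem for the IB method with a freely moving elastic interface.

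**Key words and phrases:** immersed boundary method, Peskin problem, discrete delta function, energy stability, rough and refined error estimates

**AMS subject classification:** 65M06, 65M12, 65M15, 74F10, 76D07

## 1. Introduction

Let $\Omega=(\mathbb R/\mathbb Z)^2$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. The Peskin problem is the system

$$-\Delta u+\nabla p=\int_{\mathbb T}X_{\theta\theta}\,\delta(x-X(\theta,t))\,d\theta,\qquad \nabla\cdot u=0,\qquad \int_\Omega u\,dx=0, \tag{1.1}$$

$$X_t=u(X,t). \tag{1.2}$$

Here $X(\cdot,t):\mathbb T\to\mathbb R^2$ is a closed Hookean fiber, $\theta$ is its material coordinate, $u$ is the fluid velocity and $p$ is the pressure. The viscosity and the stiffness are normalized to one.

This is the basic model behind the IB method. Peskin introduced the method for blood flow around heart valves [12], and it has become a standard tool for fluid-structure interaction [13]. Well-posedness of the continuous problem in the plane was established in [5, 10].

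The system has a variational structure. Let $\mathcal S_X$ map a force density on the curve to the velocity it induces on the curve. Then

$$X_t=-\mathcal S_X\,\delta_XE,\qquad E(X)=\frac12\int_{\mathbb T}|X_\theta|^2d\theta,\qquad \frac{dE}{dt}=-\int_\Omega|\nabla u|^2dx.$$

Thus (1.1)–(1.2) is a gradient flow of a convex energy with a nonlocal, non-constant mobility.

Whether the IB method converges for such a moving interface is a long-standing question. Mori [9] proved convergence of the velocity when the curve and the force are prescribed, and Liu and Mori [7] obtained local and $L^p$ estimates in that stationary setting. Tong [14] treated the dynamic problem with a regularized delta function, but without a grid. Milewski and Peskin [8] treated a moving, elastically bound particle whose kernel has a fixed width. Unconditionally stable discretizations were given in [11]. We know of no error estimate that includes both the motion of the interface and a kernel that shrinks with the grid.

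There are three obstacles. First, $\nabla u$ jumps across the curve, so the tangential derivative of the interpolated velocity has an $O(1)$ truncation error. Second, the same jump makes the squared error in $\nabla u$ linear in the displacement of the curve, so an energy estimate alone does not close. Third, the discrete mobility is degenerate when the markers are dense, so it need not damp oscillations below the grid scale.

Our strategy resembles in outline the work of Liu, Wang, Wise, Yue and Zhou [6] on the Poisson-Nernst-Planck system, whose terminology we adopt. They treat the mobility explicitly and the convex energy implicitly, and they compare the numerical solution with a corrected profile. A rough estimate then controls the nonlinearity, and a refined estimate gives the full order.

In [6] the correction is a smooth asymptotic expansion. Here it is a local modification which moves the jump of $\nabla u$ away from the numerical markers. For the position error $e$, the rough estimate bounds $\|e_\theta\|_{L^2}^2$ by a time integral of $\|e\|_{L^1}$. The refined estimate bounds $\|e\|_{L^1}$ by a time integral of $\|e_\theta\|_{L^2}^2$. The two close on the sum of these quantities, and no coercivity of the discrete mobility is needed.

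We borrow four ideas: Lipschitz truncation [1], Aubin–Nitsche duality, the small scale decomposition [3, 10], and the modification of a strong velocity near an interface, used for weak-strong uniqueness in [2].

Section 2 describes the scheme, and Section 3 records its solvability and energy stability. The convergence theorem is stated and proved in Section 4. Section 5 contains some closing remarks.

## 2. The fully discrete numerical scheme

### 2.1. The spatial discretization

We use the staggered (MAC) grid with $h=1/N$. The first velocity component is stored at $(ih,(j+\frac12)h)$, and the second at $((i+\frac12)h,jh)$. Let $\mathcal V_h$ be the space of periodic grid fields with zero mean and zero discrete divergence. These are exactly the discrete curls of periodic functions on the nodes $(ih,jh)$.

Each first difference quotient of $z\in\mathcal V_h$ is assigned to the midpoint of its two grid points, and is extended as a constant to the square of side $h$ centered there. This defines a piecewise constant matrix $\nabla_hz$. We set

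$$a_h(w,z)=\int_\Omega\nabla_hw:\nabla_hz\,dx,$$

and write $\|\cdot\|$ for the $L^2(\Omega)$ norm.

The discrete delta function is $\delta_h(x)=h^{-2}\varphi(x_1/h)\varphi(x_2/h)$, periodized. We only assume that $\varphi$ is Lipschitz, has compact support, and satisfies

$$\sum_{i\in\mathbb Z}\varphi(r-i)=1,\qquad \sum_{i\in\mathbb Z}(r-i)\varphi(r-i)=0\qquad(r\in\mathbb R). \tag{2.1}$$

Peskin's four-point kernel [13], the three-point kernel, and the centered B-splines of positive degree are all admissible. The interpolation operator is

$$I_hz(x)=h^2\sum_yz(y)\,\delta_h(y-x),$$

where each component is summed over its own grid.

The markers are labeled by $\theta_j=j\sigma$, with $\sigma=2\pi/M$. Marker functions are identified with their piecewise linear interpolants on $\mathbb T$, and $P_\sigma$ denotes nodal interpolation. We write $(\cdot,\cdot)$ for the $L^2(\mathbb T)$ product, $\|\cdot\|_q$ for the $L^q(\mathbb T)$ norm, and $|\cdot|_\alpha$ for the full $C^\alpha(\mathbb T)$ norm.

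### 2.2. The numerical scheme

Let $t_n=n\tau$, $Y^0=P_\sigma X(\cdot,0)$ and $\kappa\in\{0,1\}$. Given $Y^n$, find $w^n\in\mathcal V_h$, a pressure $p^n$, and $Y^{n+1}$ such that

$$-\Delta_hw^n+\nabla_hp^n=\sigma\sum_j\frac{Y^{n+\kappa}_{j+1}-2Y^{n+\kappa}_j+Y^{n+\kappa}_{j-1}}{\sigma^2}\,\delta_h(\cdot-Y^n_j), \tag{2.2}$$

$$Y_j^{n+1}=Y_j^n+\tau I_hw^n(Y^n_j). \tag{2.3}$$

The choice $\kappa=0$ is the usual explicit IB method. For $\kappa=1$ the mobility is explicit and the elastic force is implicit.

Let $J^nz$ be the marker function with values $I_hz(Y_j^n)$. Summation by parts turns the scheme into

$$a_h(w^n,z)=-\big(Y^{n+\kappa}_\theta,(J^nz)_\theta\big)\quad\forall z\in\mathcal V_h,\qquad Y^{n+1}=Y^n+\tau J^nw^n. \tag{2.4}$$

## 3. Unique solvability and energy stability analyses

The following result is known; see [11].

**Theorem 3.1.** *For any $Y^n$ and $\tau>0$, the scheme determines $w^n$ and $Y^{n+1}$ uniquely. If $\kappa=1$, then*

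$$E(Y^{n+1})+\tau\|\nabla_hw^n\|^2\le E(Y^n).$$

*Proof.* The case $\kappa=0$ is a discrete Stokes problem. For $\kappa=1$, (2.4) says that $w^n$ minimizes the strictly convex quadratic functional $\frac\tau2a_h(z,z)+E(Y^n+\tau J^nz)$ over $\mathcal V_h$. Taking $z=w^n$ in (2.4) and using the convexity of $E$ gives the inequality. ∎

## 4. Convergence analysis in $\ell^\infty(0,T;L^q)$

Assume that the exact solution satisfies $X\in C^\infty(\mathbb T\times[0,T])$ and that, for some $\lambda\in(0,1]$,

$$\operatorname{dist}_\Omega\big(X(\theta,t),X(\theta',t)\big)\ge\lambda|\theta-\theta'|. \tag{4.1}$$

Here $|\theta-\theta'|$ is the distance in $\mathbb T$. Our main result is the following.

**Theorem 4.1.** *Fix $C_0>0$ and $q\in[1,2)$. There are $h_0,c,C>0$, depending only on $X,T,\varphi,C_0,q$, with the following property. Let $h\le h_0$ and $\sigma\le C_0h$. Suppose that*

$$\tau\le ch\ \text{ if }\kappa=0,\qquad \tau\le c/|\ln h|\ \text{ if }\kappa=1.$$

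*Then, for all $t_n\le T$,*

$$\|Y^n-X(t_n)\|_q+\|Y^n_\theta-X_\theta(t_n)\|_2^2+\tau\sum_{m<n}\|\nabla_hw^m-\nabla u(t_m)\|^2\le C(h+\tau). \tag{4.2}$$

Define

$$e^n=Y^n-P_\sigma X(t_n),\qquad \Lambda_n=h+\|e^n\|_1+\|e^n_\theta\|_2^2.$$

We argue by induction under the a-priori assumption

$$\Lambda_n|\ln h|\le1,\qquad\text{and also }\ \tau\Lambda_n\le c_1h^2\ \text{ if }\kappa=0. \tag{4.3}$$

The constant $c_1$ is fixed in Section 4.3. The second condition is not used before then.

Let $q'$ be the exponent conjugate to $q$, and put

$$\beta=\tfrac12+\tfrac1{q'}<1,\qquad \alpha=\tfrac{1-\beta}2\in(0,\tfrac14],\qquad\text{so that}\quad \alpha+\tfrac1{q'}=\tfrac\beta2.$$

In Sections 4.1 and 4.2 the level $n$ is fixed and dropped from the notation. We write $X_j=X(\theta_j)$, $\Gamma=X(\mathbb T)$ and $d(x)=\operatorname{dist}(x,\Gamma)$. The inside and outside of $\Gamma$ are $\Omega^-$ and $\Omega^+$. All constants are independent of $n,h,\sigma,\tau$.

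### 4.1. Preliminary estimates

**The single layer potential.** For $g:\mathbb T\to\mathbb R^2$, let $V=V[g]$ be the mean-zero, divergence-free field satisfying

$$\int_\Omega\nabla V:\nabla z\,dx=(g,z\circ X) \tag{4.4}$$

for all mean-zero, divergence-free $z\in H^1(\Omega)$. Set $\mathcal Sg=V[g]\circ X$.

We have $V=\int\mathbb G(\cdot-X(\theta))g(\theta)\,d\theta$, where $\mathbb G$ is the periodic Stokeslet. Near the origin, $\mathbb G$ differs from $\frac1{4\pi}(-\ln|x|\,I+x\otimes x/|x|^2)$ by a smooth function. By the classical Hölder estimate for layer potentials on smooth curves (see [4, Chapter 3]), $V$ is continuous and, for $0<\gamma<1$,

$$\|V\|_{C^{1,\gamma}(\overline{\Omega^\pm})}\le C|g|_\gamma,\qquad |D^2V(x)|\le C\,d(x)^{\gamma-1}|g|_\gamma. \tag{4.5}$$

The second bound follows from the first by interior estimates, since $V$ is biharmonic off $\Gamma$.

By (4.1), the matrix $\mathbb G(X(\theta)-X(\theta'))+\frac1{4\pi}\ln|2\sin\frac{\theta-\theta'}2|\,I$ is smooth in $(\theta,\theta',t)$. Therefore

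$$\mathcal S=\tfrac14|\partial_\theta|^{-1}+\mathcal K, \tag{4.6}$$

where $\mathcal K$ has a smooth kernel, and $|\partial_\theta|^{-1}$ has symbol $1/|k|$ for $k\ne0$ and annihilates constants.

**A divergence-free reconstruction.** Let $z\in\mathcal V_h$ have nodal stream function $\psi_{ij}$, and let $B_2$ be the centered quadratic B-spline. With $\nabla^\perp=(\partial_2,-\partial_1)$, define

$$R_hz=\nabla^\perp\sum_{i,j}\psi_{ij}B_2(x_1/h-i)B_2(x_2/h-j).$$

This field is Lipschitz and is admissible in (4.4). The derivative of a B-spline is a difference of two B-splines of lower degree, which gives two properties.

- Each component of $R_hz(x)$ is a convex combination of nearby values of that component of $z$.
- Each entry of $\nabla R_hz$ equals $\sum_yc_y\,b((x-y)/h)$. Here $c_y$ is the value of the same entry of $\nabla_hz$ on the square centered at $y$. The function $b\ge0$ is bounded, is supported in $B(0,2)$, and has integral one.

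Put $m(x,r)=\|\nabla_hz\|_{L^2(B(x,r))}$. These properties and (2.1) give a constant $K_0$, which we also take to bound the stencil radius of $I_h$ in units of $h$, such that

$$\begin{gathered}|I_hz-R_hz|(x)+h|\nabla I_hz(x)|+h|\nabla R_hz(x)|\le Cm(x,K_0h),\\ \|\nabla R_hz\|_{L^2(B(x,r))}\le Cm(x,r+K_0h).\end{gathered} \tag{4.7}$$

We also use the two-dimensional discrete Sobolev inequality

$$\max|z|\le C|\ln h|^{1/2}\|\nabla_hz\|. \tag{4.8}$$

**Good and bad markers.** Set

$$K=K_0+3+C_0(1+\max|X_\theta|),\qquad c_0=\frac{\lambda}{6K},\qquad \varrho_j=h+|e_j|.$$

Call $j$ *good* if $|e_l-e_j|\le c_0|\theta_l-\theta_j|$ for all $l$, and *bad* otherwise. Note that $\sigma\sum_j\varrho_j\le C\Lambda$. Also $\max\varrho_j\le C\Lambda^{1/2}$, which is small by (4.3) when $h_0$ is small.

**Lemma 4.1.**

*(a) We have $\sigma\,\#\{\text{bad }j\}\le C\Lambda$.*

*(b) Let numbers $r_j\ge h$ be given on a set of good indices, with $|r_j-r_l|\le c_0|\theta_j-\theta_l|$. Then, for $Z=X$ or $Z=Y$,*

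$$\sum_j\frac{\sigma}{r_j}\,m(Z_j,Kr_j)^2\le C\|\nabla_hz\|^2.$$

*(c) For each fixed $L$, the set $\bigcup_{j\text{ good}}B(X_j,L\varrho_j)$ has area at most $C_L\Lambda$.*

*Proof.* (a) At a bad index, the discrete maximal function of $|e_\theta|$ exceeds $c_0$. The $\ell^2$ maximal inequality gives the claim.

(b) It suffices to bound, for each $x$, the sum of $\sigma/r_j$ over the indices with $x\in B(Z_j,Kr_j)$. Let $j,l$ be two such indices. They are good, so (4.1) gives

$$\tfrac\lambda2|\theta_j-\theta_l|\le\operatorname{dist}_\Omega(Z_j,Z_l)\le K(r_j+r_l).$$

Hence $|r_j-r_l|\le(r_j+r_l)/3$, that is, $r_j/2\le r_l\le2r_j$. All these indices therefore lie within $6Kr_j/\lambda$ of $\theta_j$. Since $\sigma\le C_0r_j$, there are at most $Cr_j/\sigma$ of them, and the sum is bounded.

(c) Consider the arcs $A_j=\{|\theta-\theta_j|\le\varrho_j\}$ for good $j$. Select a disjoint subfamily greedily, in order of decreasing $\varrho_j$. Every arc meets a selected arc of at least its own length. The union in (c) is thus covered by balls $B(X_j,C_L\varrho_j)$ with $j$ selected.

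Each $A_j$ contains at least $\varrho_j/\sigma$ nodes $\theta_l$, and $\varrho_l\ge\varrho_j/2$ at each of them. So

$$\sum_{j\text{ selected}}\varrho_j^2\le2\sigma\sum_l\varrho_l\le C\Lambda.\qquad∎$$

The next lemma compares a grid field on the numerical curve with its reconstruction on the exact curve.

**Lemma 4.2.** *For all $z\in\mathcal V_h$,*

$$\|Jz-(R_hz)\circ X\|_1\le C\Lambda^{1/2}\|\nabla_hz\|, \tag{4.9}$$

$$\|(Jz)_\theta\|_2^2\le C_1h^{-2}\Lambda\|\nabla_hz\|^2. \tag{4.10}$$

*Proof.* The left side of (4.9) is at most $\sigma\sum_j\omega_j$, where

$$\omega_j=\max_{|\theta-\theta_j|\le\sigma}|I_hz(Y_j)-R_hz(X(\theta))|.$$

By (4.8), Lemma 4.1(a) and (4.3), the bad indices contribute at most

$$C\Lambda|\ln h|^{1/2}\|\nabla_hz\|\le C\Lambda^{1/2}\|\nabla_hz\|.$$

Let $j$ be good, and let $k_j\ge0$ be the largest integer with $2^{-k_j}\varrho_j\ge h$. Consider the averages of $R_hz$ over the balls of radii $2^{-k}\varrho_j$, $0\le k\le k_j$, centered at $X_j$ and at $Y_j$. We compare successive averages by the Poincaré inequality. The two largest balls both lie in $B(X_j,2\varrho_j)$, and at the smallest scale we use the pointwise bounds in (4.7). This gives

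$$\omega_j\le C\sum_{k=0}^{k_j}\Big(m(X_j,K2^{-k}\varrho_j)+m(Y_j,K2^{-k}\varrho_j)\Big).$$

For fixed $k$, apply Lemma 4.1(b) with $r_j=2^{-k}\varrho_j$ on the good indices with $k_j\ge k$. By the Cauchy–Schwarz inequality,

$$\sigma\sum_jm(Z_j,Kr_j)\le C\Big(\sigma\sum_jr_j\Big)^{1/2}\|\nabla_hz\|\le C2^{-k/2}\Lambda^{1/2}\|\nabla_hz\|.$$

Summing over $k$ proves (4.9).

For (4.10), consider the cell $(\theta_j,\theta_{j+1})$. If $j$ is good, (4.7) gives $|(Jz)_\theta|\le Ch^{-1}m(Y_j,Kh)$ there. By Lemma 4.1(b) with $r_j=h$, these cells contribute at most $Ch^{-1}\|\nabla_hz\|^2$.

If $j$ is bad, then $|(Jz)_\theta|\le Ch^{-1}(1+|e_\theta|)\|\nabla_hz\|$. By Lemma 4.1(a), these cells contribute at most $Ch^{-2}\Lambda\|\nabla_hz\|^2$. Since $h\le\Lambda$, (4.10) follows. ∎

### 4.2. Consistency analysis: a corrected velocity profile

We now construct a grid approximation of $V[g]$ whose gradient does not jump near the good markers. It depends on the numerical solution, but it is never differentiated in time.

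**Lemma 4.3.** *For every $g\in C^{1/2}(\mathbb T)$ there is $V_h[g]\in\mathcal V_h$ with the following properties. Define*

$$\rho_g=JV_h[g]-P_\sigma\mathcal Sg,\qquad \mathcal E_g(z)=(g,Jz)-a_h(V_h[g],z).$$

*Then*

$$\|\nabla_hV_h[g]\|_{L^\infty}\le C|g|_\alpha,\qquad\|\nabla_hV_h[g]-\nabla V[g]\|_{L^1}\le C\Lambda|g|_\alpha, \tag{4.11}$$

$$\|\rho_g\|_1\le C\Lambda|g|_\alpha,\qquad \|(\rho_g)_\theta\|_2\le C\Lambda^{1/2}|g|_{1/2}, \tag{4.12}$$

$$|\mathcal E_g(z)|\le C\Lambda^{1/2}|g|_\alpha\|\nabla_hz\|\qquad\forall z\in\mathcal V_h. \tag{4.13}$$

*Moreover, for $f,g\in C^{1/2}(\mathbb T)$,*

$$|\mathcal E_f(V_h[g])|\le C\Lambda|f|_\alpha|g|_\alpha. \tag{4.14}$$

*Proof.* **Construction.** Write $V=V[g]=\nabla^\perp\psi$, with $\psi$ periodic and of mean zero. Extend $\psi|_{\Omega^-}$ to a function $\psi^-$ on $\Omega$ by a higher order reflection, which is bounded in both $C^{2,\alpha}$ and $C^{2,1/2}$. Put $V^-=\nabla^\perp\psi^-$.

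Since $V$ is continuous, $\psi^--\psi$ and its gradient vanish on $\Gamma$. By (4.5),

$$|D^k(\psi^--\psi)|\le Cd^{\,2-k}|g|_\alpha\quad\text{in }\Omega^+\text{ near }\Gamma,\qquad k=0,1,2. \tag{4.15}$$

Let $\mathcal N=\bigcup_{j\text{ good}}B(X_j,2K\varrho_j)$. Take a smooth $\eta\ge0$ with integral one, supported in $B(0,\frac14)$. For $x\in\Omega^+$ define

$$\chi(x)=\int\mathbf 1_{\mathcal N}\big(x+d(x)y\big)\,\eta(y)\,dy.$$

Because $d(x)\le|x-X_j|$, we have $\chi=1$ on $B(X_j,K\varrho_j)\cap\Omega^+$ for good $j$. For the same reason, $\chi$ vanishes outside $\bigcup_{j\text{ good}}B(X_j,3K\varrho_j)$. This set lies in a tubular neighborhood of $\Gamma$, where $d$ is smooth on each side. Changing variables so that derivatives fall on $\eta$ gives $|D^k\chi|\le Cd^{-k}$ for $k\le2$.

Set $\tilde\psi=\psi$ in $\overline{\Omega^-}$ and $\tilde\psi=\psi+\chi(\psi^--\psi)$ in $\Omega^+$. By (4.15), the field $\tilde V=\nabla^\perp\tilde\psi$ satisfies

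$$\operatorname{Lip}\tilde V\le C|g|_\alpha,\qquad \tilde V=V\text{ on }\Gamma,\qquad \tilde V=V^-\text{ on }B(X_j,K\varrho_j)\text{ for good }j. \tag{4.16}$$

Let $\Pi_h$ average the normal component of a field over each grid edge, and define $V_h[g]=\Pi_h\tilde V$. This is the discrete curl of the nodal values of $\tilde\psi$, so it belongs to $\mathcal V_h$.

**Proof of (4.11).** The first bound follows from (4.16). Let

$$\Sigma=\{d\le6h\}\cup\bigcup_{j\text{ good}}B(X_j,(3K+3)\varrho_j).$$

Its area is at most $C\Lambda$, by Lemma 4.1(c). For $x\notin\Sigma$ we have $\tilde V=V$ on $B(x,3h)$, and each entry of $\nabla_hV_h[g](x)$ is an average of values of the same entry of $\nabla V$ in that ball. By (4.5), the error at $x$ is at most $Ch\,d(x)^{\alpha-1}|g|_\alpha$. Since $d^{\alpha-1}$ is integrable, the second bound follows.

**Proof of (4.12).** By (2.1), the local operator $I_h\Pi_h$ reproduces affine fields. Subtracting a constant, or a first order Taylor polynomial, on each stencil gives

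$$\begin{gathered}|I_h\Pi_h\tilde V-\tilde V|\le Ch|g|_\alpha,\qquad \operatorname{Lip}(I_h\Pi_h\tilde V)\le C|g|_\alpha,\\ \operatorname{Lip}(I_h\Pi_hV^--V^-)\le Ch^{1/2}|g|_{1/2}.\end{gathered} \tag{4.17}$$

Hence $|\rho_g(\theta_j)|\le C\varrho_j|g|_\alpha$ for all $j$, which proves the first estimate.

On a cell $(\theta_j,\theta_{j+1})$ with $j$ bad, we have $|(\rho_g)_\theta|\le C(1+|e_\theta|)|g|_\alpha$.

If $j$ is good, the stencils at $Y_j$ and $Y_{j+1}$ lie in $B(X_j,K\varrho_j)$. So $\tilde V$ may be replaced by $V^-$, and also $\mathcal Sg=V^-\circ X$. By the last bound in (4.17), replacing $I_h\Pi_hV^-$ by $V^-$ changes $(\rho_g)_\theta$ by at most $Ch^{1/2}|g|_{1/2}$. What remains is the cell average of

$$\nabla V^-(Y)\,Y_\theta-\nabla V^-(P_\sigma X)\,(P_\sigma X)_\theta.$$

This is at most $C(|e_\theta|+\varrho_j^{1/2})|g|_{1/2}$. Squaring, summing over all cells and using Lemma 4.1(a) gives the second estimate.

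**Proof of (4.13).** Using $R_hz$ as a test field in (4.4), we obtain

$$\mathcal E_g(z)=\big(g,Jz-(R_hz)\circ X\big)+\int_\Omega\nabla V:(\nabla R_hz-\nabla_hz)+\int_\Omega(\nabla V-\nabla_hV_h[g]):\nabla_hz.$$

The first term is bounded by (4.9). The last is bounded by (4.11), interpolated between $L^1$ and $L^\infty$.

In the middle term, each value $c_y$ is multiplied by $h^2$ times a difference of two averages of $\nabla V$ within $B(y,2h)$. This term is therefore at most $C\|\omega\|\,\|\nabla_hz\|$, where $\omega(x)$ is the oscillation of $\nabla V$ on $B(x,3h)$. By (4.5),

$$\omega\le C|g|_\alpha\min(1,h/d),\qquad\text{so}\qquad\|\omega\|\le Ch^{1/2}|g|_\alpha.$$

**Proof of (4.14).** Since $(f,\mathcal Sg)=\int_\Omega\nabla V[f]:\nabla V[g]$, we have

$$\mathcal E_f(V_h[g])=(f,\rho_g)+(f,P_\sigma\mathcal Sg-\mathcal Sg)+\int_\Omega\big(\nabla V[f]:\nabla V[g]-\nabla_hV_h[f]:\nabla_hV_h[g]\big).$$

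The first term is bounded by (4.12). The second is at most $C\sigma|f|_\alpha|g|_\alpha$, because $\mathcal Sg$ is Lipschitz. The third is bounded by (4.11). ∎

### 4.3. A rough error estimate

Assume (4.3) at level $n$. The operators $J$, $\mathcal S$, $V$ and $V_h$ all refer to this level. Put

$$f=X_{\theta\theta}(t_{n+\kappa}),\qquad v=w^n-V_h[f],\qquad \mathcal D_n=\|\nabla_hv\|^2,\qquad \xi=e^{n+1}-e^n.$$

Since $X_t(t_n)=\mathcal SX_{\theta\theta}(t_n)$, the temporal truncation error

$$\zeta=P_\sigma\Big(\mathcal Sf-\frac{X(t_{n+1})-X(t_n)}\tau\Big)$$

satisfies $\|\zeta\|_{W^{1,\infty}}\le C\tau$. For every marker function $b$ we have $-((P_\sigma X(t_{n+\kappa}))_\theta,b_\theta)=(f,b)$. Thus (2.4) yields the error equations

$$\xi/\tau=Jv+\rho_f+\zeta, \tag{4.18}$$

$$a_h(v,z)=-\big(e^{n+\kappa}_\theta,(Jz)_\theta\big)+\mathcal E_f(z)\qquad\forall z\in\mathcal V_h. \tag{4.19}$$

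Take $z=v$ in (4.19), and eliminate $Jv$ by (4.18):

$$\frac{\|e^{n+1}_\theta\|_2^2-\|e^n_\theta\|_2^2}{2\tau}+\frac{2\kappa-1}{2\tau}\|\xi_\theta\|_2^2+\mathcal D_n=\big(e_\theta^{n+\kappa},(\rho_f+\zeta)_\theta\big)+\mathcal E_f(v). \tag{4.20}$$

By (4.12) and (4.13), the right side is at most $\frac14\mathcal D_n+C(\Lambda_n+\Lambda_{n+1}+\tau)$.

If $\kappa=1$, the second term on the left is nonnegative. If $\kappa=0$, we fix $c_1=\min\{1,1/(4C_1)\}$. Then (4.3) implies $\tau\le h\le\Lambda_n$, and (4.10), (4.12) and (4.18) give

$$\|\xi_\theta\|_2^2\le2C_1\tau^2h^{-2}\Lambda_n\mathcal D_n+C\tau^2\Lambda_n\le\tfrac12\tau\mathcal D_n+C\tau^2\Lambda_n. \tag{4.21}$$

In both cases, we arrive at the rough estimate

$$\|e^{n+1}_\theta\|_2^2-\|e^n_\theta\|_2^2+\tau\mathcal D_n\le C\tau(\Lambda_n+\Lambda_{n+1}+\tau). \tag{4.22}$$

**Remark 4.1.** The right side of (4.22) contains the first power of $\|e\|_1$. On its own, (4.22) therefore resembles $y'\le C\sqrt y$ and does not imply convergence. We need a bound for $\|e\|_1$ that is quadratic in the energy error.

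### 4.4. A refined error estimate

Let $g\in C^{1/2}(\mathbb T)$. Test (4.18) with $g$, and write $(g,Jv)=a_h(v,V_h[g])+\mathcal E_g(v)$. Then apply (4.19) with $z=V_h[g]$. Since $e_\theta^{n+\kappa}$ is piecewise constant, $P_\sigma$ can be dropped from the leading term. We obtain

$$(g,\xi/\tau)+\big(e^{n+\kappa}_\theta,(\mathcal Sg)_\theta\big)=-\big(e_\theta^{n+\kappa},(\rho_g)_\theta\big)+\mathcal E_f(V_h[g])+\mathcal E_g(v)+(g,\rho_f+\zeta). \tag{4.23}$$

Lemma 4.3 bounds the right side by

$$C|g|_{1/2}(\Lambda_n+\Lambda_{n+1}+\tau)+C|g|_\alpha\Lambda_n^{1/2}\mathcal D_n^{1/2}. \tag{4.24}$$

If $\kappa=0$, we replace $e^n$ by $e^{n+1}$ on the left of (4.23). This costs at most $C|g|_\alpha\|\xi_\theta\|_2$, which is also bounded by (4.24), because of (4.21) and $\tau\le\Lambda_n$.

Next, (4.6) gives

$$\big(e^{n+1}_\theta,(\mathcal Sg)_\theta\big)=\tfrac14\big(|\partial_\theta|e^{n+1},g\big)-\big(e^{n+1},(\mathcal Kg)_{\theta\theta}\big),$$

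and the last term is at most $C\Lambda_{n+1}\|g\|_\infty$ in absolute value. We conclude that

$$\frac{e^{n+1}-e^n}\tau+\frac14|\partial_\theta|e^{n+1}=\mathcal R^n, \tag{4.25}$$

where $\mathcal R^n\in L^2(\mathbb T)$ and $|(\mathcal R^n,g)|$ is bounded by (4.24). Thus the error satisfies a uniformly parabolic equation, even though the discrete mobility may be degenerate.

Let $Q=(1+\frac\tau4|\partial_\theta|)^{-1}$. Its powers are averages of the Poisson semigroup:

$$Q^k=\frac1{(k-1)!}\int_0^\infty s^{k-1}e^{-s}\,e^{-s\tau|\partial_\theta|/4}\,ds.$$

The Poisson kernel satisfies $|e^{-r|\partial_\theta|}g_0|_\gamma\le C(1+r^{-\gamma-1/q'})\|g_0\|_{q'}$. For fixed $a<1$, the moment of $s^{-a}$ against the above weight is at most $Ck^{-a}$. Hence, for $k\ge1$ and $t_k\le T$,

$$|Q^kg_0|_{1/2}\le Ct_k^{-\beta}\|g_0\|_{q'},\qquad |Q^kg_0|_\alpha\le Ct_k^{-\beta/2}\|g_0\|_{q'}. \tag{4.26}$$

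Now suppose that (4.3) holds at the levels $0,\dots,n-1$. Since $e^0=0$, (4.25) gives

$$(e^n,g_0)=\tau\sum_{m<n}(\mathcal R^m,Q^{n-m}g_0).$$

Take the supremum over $\|g_0\|_{q'}\le1$. By (4.24), (4.26) and Young's inequality,

$$\|e^n\|_q\le C\tau\sum_{m<n}t_{n-m}^{-\beta}(\Lambda_m+\Lambda_{m+1}+\tau)+C\tau\sum_{m<n}\mathcal D_m.$$

The last sum is controlled by summing the rough estimate (4.22). Combining the two estimates, we find

$$\Lambda_n+\|e^n\|_q+\tau\sum_{m<n}\mathcal D_m\le C(h+\tau)+C\tau\sum_{m=0}^nt_{n+1-m}^{-\beta}\Lambda_m. \tag{4.27}$$

The same inequality holds at all earlier levels. For $\mu>0$, let $A=\max_{m\le n}e^{-\mu t_m}\Lambda_m$. Then (4.27) implies

$$A\le C(h+\tau)+C\big(\tau^{1-\beta}+\mu^{\beta-1}\big)A.$$

For $\mu$ large and $\tau$ small, the last term is absorbed. Substituting back into (4.27) gives

$$\Lambda_n+\|e^n\|_q+\tau\sum_{m<n}\mathcal D_m\le C_*(h+\tau), \tag{4.28}$$

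where $C_*$ does not depend on $n$, or on the small constants $c$ and $h_0$.

**Recovery of the a-priori assumption (4.3).** At the initial level, $\Lambda_0=h$, so (4.3) holds when $c$ and $h_0$ are small. At level $n$, (4.28) gives

$$\Lambda_n|\ln h|\le C_*(h+\tau)|\ln h|\le1$$

for $c$ and $h_0$ small. If $\kappa=0$, it also gives

$$\tau\Lambda_n\le C_*c(1+c)h^2\le c_1h^2.$$

The induction is complete, and (4.28) holds for all $t_n\le T$.

Finally, $\|X-P_\sigma X\|_{W^{1,\infty}}\le Ch$. At level $m$, (4.5) and (4.11) give

$$\|\nabla_hw^m-\nabla u(t_m)\|\le\mathcal D_m^{1/2}+\|\nabla_hV_h[f]-\nabla V[f]\|+C\tau\le\mathcal D_m^{1/2}+C\Lambda_m^{1/2}+C\tau.$$

Together with (4.28), these bounds prove (4.2) and Theorem 4.1. ∎

**Remark 4.2.** The Gagliardo–Nirenberg inequality and (4.2) give

$$\|Y^n-X(t_n)\|_\infty\le C(h+\tau)^{(q+1)/(q+2)}.$$

The markers therefore converge uniformly, with every order below $3/4$.

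## 5. Concluding remarks

We have shown that the explicit and semi-implicit IB schemes converge with first order for the Peskin problem, on any time interval on which the exact curve is smooth and embedded. The kernel needs only the two moment conditions (2.1), and there is no lower bound on the marker spacing.

The corrected velocity removes the effect of the jump in $\nabla u$ at most markers. The remaining markers occupy a parameter set whose measure is controlled by the energy error. The rough and refined estimates then close as a pair.

The analysis is restricted to two-dimensional periodic Stokes flow with a Hookean fiber. It does not cover fluid inertia, nonlinear tension laws or membranes in three dimensions, and it does not give first order in the maximum norm.

## References

1. E. Acerbi and N. Fusco, Semicontinuity problems in the calculus of variations, *Arch. Rational Mech. Anal.* 86 (1984).
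2. J. Fischer and S. Hensel, Weak–strong uniqueness for the Navier–Stokes equation for two fluids with surface tension, *Arch. Ration. Mech. Anal.* 236 (2020).
3. T. Y. Hou, J. S. Lowengrub and M. J. Shelley, Removing the stiffness from interfacial flows with surface tension, *J. Comput. Phys.* 114 (1994).
4. O. A. Ladyzhenskaya, *The Mathematical Theory of Viscous Incompressible Flow*, 2nd ed., Gordon and Breach, 1969. For the Hölder estimate up to the boundary, see also C. Miranda, Sulle proprietà di regolarità di certe trasformazioni integrali, *Atti Accad. Naz. Lincei Mem.* (8) 7 (1965).
5. F.-H. Lin and J. Tong, Solvability of the Stokes immersed boundary problem in two dimensions, *Comm. Pure Appl. Math.* 72 (2019).
6. C. Liu, C. Wang, S. M. Wise, X. Yue and S. Zhou, A positivity-preserving, energy stable and convergent numerical scheme for the Poisson-Nernst-Planck system, *Math. Comp.* 90 (2021); arXiv:2009.08076.
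7. Y. Liu and Y. Mori, Properties of discrete delta functions and local convergence of the immersed boundary method, *SIAM J. Numer. Anal.* 50 (2012); $L^p$ convergence of the immersed boundary method for stationary Stokes problems, *ibid.* 52 (2014).
8. A. Milewski and C. S. Peskin, Convergence of the immersed boundary method for an elastically bound particle immersed in a 2D Navier-Stokes fluid, preprint (2025).
9. Y. Mori, Convergence proof of the velocity field for a Stokes flow immersed boundary method, *Comm. Pure Appl. Math.* 61 (2008).
10. Y. Mori, A. Rodenberg and D. Spirn, Well-posedness and global behavior of the Peskin problem of an immersed elastic filament in Stokes flow, *Comm. Pure Appl. Math.* 72 (2019).
11. E. P. Newren, A. L. Fogelson, R. D. Guy and R. M. Kirby, Unconditionally stable discretizations of the immersed boundary equations, *J. Comput. Phys.* 222 (2007).
12. C. S. Peskin, Flow patterns around heart valves: a numerical method, *J. Comput. Phys.* 10 (1972).
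13. C. S. Peskin, The immersed boundary method, *Acta Numer.* 11 (2002).
14. J. Tong, Regularized Stokes immersed boundary problems in two dimensions: well-posedness, singular limit, and error estimates, *Comm. Pure Appl. Math.* 74 (2021).
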